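\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3.2cm,hmargin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{open}{Open question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Eu}{\mathbb E_{\mathrm u}}
\newcommand{\Eh}{\mathbb E_{\mathrm h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ow}{\overline w}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\avg}{avg}

\title{\bf\textsc{Random trees constructed by diffusion-limited aggregation of clusters}}
\author{Claude}
\date{Autonomous unpublished manuscript}

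\begin{document}
\maketitle

In hierarchical diffusion-limited cluster aggregation on $\Z^d$, a cluster of $2n$ particles is formed when a cluster of $n$ particles, performing a random walk from infinity, hits an independent copy of itself. We determine the scaling limit of this model for the simple random walk in high dimension, and for spread-out walks in every dimension $d\ge9$. The bonds converge to a compact random real tree, built by uniform gluing, of Hausdorff dimension $\log 2/\log(3/2)$. The cluster converges to a Brownian embedding of this tree, of dimension $\log 4/\log(3/2)=3.419\ldots$, the value predicted by physicists in 1984. We also show that the mechanism behind this limit, the mutual transparency of large clusters, fails for every walk when $3\le d\le 8$.

\section*{Introduction}

Let $d\ge3$ and let $p$ be a finitely supported probability measure on $\Z^d\setminus\{0\}$. We assume that $p$ is invariant under permutations and sign changes of the coordinates, and that its support generates $\Z^d$. We define random clusters $\A_0,\A_1,\ldots$ as follows. The cluster $\A_0$ is a single particle. To obtain $\A_{k+1}$, take two independent copies of $\A_k$. Keep the first one fixed, and let the second move rigidly as a random walk with steps $p$, started at infinity and conditioned to collide with the first. The first step that would put two particles on the same site is not performed, and these two particles are joined by a bond. If several pairs are concerned, one of them is chosen uniformly. Thus $\A_k$ is a tree whose vertices are $n=2^k$ distinct sites of $\Z^d$. Set
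\[
D=\frac{\log 2}{\log (3/2)}=1.7095\ldots
\]

\begin{theorem}[Scaling limit]\label{thm:main}
There is an absolute constant $\beta_0>0$ with the following property. If $d\ge9$ and $\max p\le\beta_0$, then there are constants $c_1,c_2>0$ such that, jointly in distribution as $n=2^k\to\infty$:
\begin{itemize}
\item the tree $\A_k$, with its uniform measure and its graph distance divided by $c_1n^{1/D}$, converges in the Gromov--Hausdorff--Prokhorov sense to a compact real tree $\T$;
\item the set $\A_k$, centered at its barycenter and divided by $c_2n^{1/(2D)}$, converges in the Hausdorff sense to the centered range $\mathcal K\subset\mathbb R^d$ of a Brownian motion indexed by $\T$.
\end{itemize}
The law of $(\T,\mathcal K)$ does not depend on $p$, and almost surely
\[
\dim_{\mathrm H}(\T)=D\qquad\text{and}\qquad\dim_{\mathrm H}(\mathcal K)=2D .
\]
\end{theorem}

The theorem covers the simple random walk when $d$ is large and, for each $d\ge9$, the walk whose steps are uniform in a large box. The tree $\T$ is the scaling limit of a much simpler recursion, in which space is ignored and the two copies are joined at independent \emph{uniform} vertices (Section \ref{sec:ghost}).

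Our second result explains the number $9$. Two clusters $A$ and $B$ collide when their relative position enters the set $A-B=\{a-b:a\in A,\,b\in B\}$. This set has at most $n^2$ points, and we call the model \emph{transparent} if its capacity is of order $n^2$.

\begin{theorem}[Critical dimension]\label{thm:critical}
Let $A$ and $B$ be independent copies of $\A_k$. Then $n^{-2}\capa(A-B)$ converges in $L^1$ to a constant $\kappa$. Under the assumptions of Theorem \ref{thm:main} we have $\kappa>0$. If $3\le d\le8$, then $\kappa=0$ for every $p$.
\end{theorem}

We prove more generally that transparency alone implies convergence to $(\T,\mathcal K)$, after normalizing by the typical distances (Proposition \ref{prop:cv}).

\medskip
\noindent\textsc{Harmonic and uniform gluing.} Curien and Haas \cite{CH} studied trees built by gluing branches at uniform points, proved that they are compact and computed their dimension; see also \cite{Sen}. They proposed this as a toy model for diffusion-limited aggregation (DLA) \cite{WS}, with the uniform measure standing in for harmonic measure. Theorem \ref{thm:main} gives a diffusion-limited model for which this substitution is exact in the scaling limit. It concerns the aggregation of clusters, and it says nothing about DLA with one particle at a time. For that model the growth exponent remains unknown; see \cite{Kes,LS} for upper bounds and \cite{DJ} for recent work.

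\medskip
Cluster aggregation was introduced in \cite{Mea,KBJ}, and its hierarchical version in \cite{BJK}. The uniform recursion, known as Sutherland's ghost, the dimension $2D$ and the critical dimension $2+4D=8.83\ldots$ are predictions due to Ball and Witten \cite{BW} and to Obukhov; see the book \cite{JB}. To our knowledge they have not been proved before, and no fractal scaling limit was known for a diffusion-limited aggregation model with bounded steps on $\Z^d$. A cluster--cluster model with infinitely many clusters is studied in \cite{BPSS}. Growth exponents have been found for one-dimensional DLA with long jumps \cite{AABK,AAK}. We use the sticking convention of those papers, and the near-additivity of capacity over distant parts, central here, already appears in \cite{AAK}. Self-similar trees of the same kind as $\T$ are studied in \cite{BS}. The alternative between large $d$ and spread-out steps is familiar from the lace expansion \cite{HS}, which we do not use.

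\medskip
The proofs go as follows. In Section \ref{sec:contact} we assume transparency. The harmonic weight of a contact then depends essentially on the small subclusters around it. These are i.i.d., so the law of large numbers makes the contact uniform on large scales, and the growth rates follow.

Section \ref{sec:transp} proves transparency and is the core of the paper. The difficulty is a circularity: a cluster is transparent if it is spread out, but we can only show that it spreads out if the earlier contacts were nearly uniform. Errors bounded in total variation would grow at each turn of this loop. We avoid this with a moment bound on the inverse capacity, which shows that the harmonic bias increases the probability of a rare event at most to its power $3/4$. On the other hand, a sum of two independent displacements is poorly spread only if both are, and this squares the error.

Section \ref{sec:limit} identifies the limit. As in \cite{CH}, the lower bound on its dimension comes from the law of the distance between two typical points.

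\begin{center}\hrulefill\ \textit{Unless stated otherwise, constants may depend on $p$ but never on $k$.}\ \hrulefill\end{center}

\section{Tracking the contact point}\label{sec:contact}

In this section $d\ge3$ and $p$ are arbitrary.

\subsection{Notation}

\noindent\textbf{Potential theory.} Let $G=\sum_{t\ge0}p^{*t}$ be the Green function. For a finite set $F$, let $\Es_F(z)$ be the probability that the walk started at $z$ never visits $F$, time $0$ included, and let
\[
\capa(F)=\sum_{y\in F}\sum_e p(e)\Es_F(y-e).
\]
We use three classical facts, see \cite[\S\S25--26]{Spi}, \cite[\S6.5]{LL} and \cite[\S2]{AAK}. The capacity is increasing in $F$. It is at most $C(1+\diam F)^{d-2}$. A walk from infinity, conditioned to hit $F$, enters it by the step from $y-e$ to $y$ with probability $p(e)\Es_F(y-e)/\capa(F)$.

\medskip
\noindent\textbf{Cells.} Clusters are considered up to translation, and they keep the record of their construction. So $\A_k$ consists of two halves, labelled $0$ and $1$, and more generally of $2^{k-j}$ \emph{cells of level $j$}, labelled by the words of length $k-j$. In particular each particle has an address in $\{0,1\}^k$. The cells of level $j$ are independent copies of $\A_j$: the later collisions only determine their relative positions. By induction, the law of $\A_k$ is invariant under permutations and sign changes of the coordinates.

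\medskip
\noindent\textbf{Contacts.} Let $A,B$ be independent copies of $\A_k$. A \emph{contact} is a triple $(a,b,e)$ with $a\in A$, $b\in B$ and $e\in\Z^d$. It prescribes to translate $B$ so that $b$ lands on $a-e$, and to join $b$ to $a$. After this, the displacement between $x\in A$ and $y\in B$ is
\begin{equation}\label{eq:disp}
(x-a)+e+(b-y).
\end{equation}
Given $(A,B)$, a contact is called \emph{uniform} if $a,b,e$ are independent, $a$ and $b$ are uniform, and $e$ has law $p$. Define
\[
w(a,b,e)=\frac{\Es_{A-B}(a-b-e)}{\#\{(a',b')\in A\times B:a'-b'=a-b\}}\in[0,1].
\]
The mean of $w$ over a uniform contact is
\[
\ow=\ow(A,B)=4^{-k}\capa(A-B).
\]
The contact used to build $\A_{k+1}$, which we call \emph{harmonic}, has density $w/\ow$ with respect to the uniform one. We write $\Eu$ and $\Eh$ for the expectation over $A$, $B$ and a uniform, respectively harmonic, contact.

For $j\le k$, let $w_j(a,b,e)$ be defined like $w$, with $A$ and $B$ replaced by the cells of level $j$ containing $a$ and $b$. Then $w_j$ is non-increasing in $j$, and
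\[
\kappa_j:=\Eu[w_j]=4^{-j}\,\E\big[\capa(\A_j-\A_j')\big],
\]
where $\A'_j$ is an independent copy of $\A_j$. Hence $\kappa_j$ decreases to a limit $\kappa\ge0$.

\subsection{Position of the contact}

\begin{proposition}\label{prop:unif}
Assume $\kappa>0$ and let $m\le k$. The harmonic contact can be coupled with a pair $(\tilde a,\tilde b)$, uniform on $A\times B$ given $(A,B)$, in such a way that $a$ and $\tilde a$ lie in the same cell of level $m$, and so do $b$ and $\tilde b$, except with probability at most
\[
\eta_m:=\kappa^{-1}\big(\kappa_{\lfloor m/2\rfloor}-\kappa+2^{1-m/4}\big).
\]
Moreover $\ow\to\kappa$ in $L^1$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Let $j=\lfloor m/2\rfloor$. For cells $I\subset A$ and $I'\subset B$ of level $m$, let $V(I,I')$ and $V_j(I,I')$ be the means of $w$ and $w_j$ over a uniform contact in $I\times I'$. Write $\avg$ for the average over all pairs $(I,I')$. We have $V\le V_j$ and $\E[\avg(V_j-V)]=\kappa_j-\kappa_k$.

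Next, $V_j(I,I')$ is the average of $\ow(J,J')$ over the cells $J\subset I$ and $J'\subset I'$ of level $j$. These variables lie in $[0,1]$ and have mean $\kappa_j$, and two of them are independent unless they share a cell. So $V_j(I,I')$ has variance at most $2^{1+j-m}$, and
\begin{equation}\label{eq:homog}
\E\big[\avg|V-\kappa_j|\big]\le\kappa\,\eta_m .
\end{equation}
Since $\ow=\avg V$, the choice $m=k$ gives the last assertion.

Given $(A,B)$, the pair of cells containing $a$ and $b$ has density $V/\ow$ with respect to the uniform law. Its total variation distance to that law is
\[
\frac12\avg\Big|\frac V{\ow}-1\Big|\le\frac{|\ow-\kappa_j|+\avg|V-\kappa_j|}{2\kappa_j}\le\frac{\avg|V-\kappa_j|}{\kappa}.
\]
Couple it optimally with a uniform pair of cells, pick $\tilde a,\tilde b$ uniformly in these cells, and use \eqref{eq:homog}.
\end{proof}

\subsection{Size of the cluster}

We treat two distances at once. Either $\delta$ is the graph distance and $(r,\rho)=(1,3/2)$, or $\delta$ is the Euclidean distance and $(r,\rho)=(2,\sqrt{3/2})$. In both cases bonds have length at most some constant $L\ge1$, and gluing does not change distances inside a cell. Let $\Delta_k$ be the diameter of $\A_k$, and set
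\[
R_k=1+\|\delta(x,y)\|_r ,
\]
where $x,y$ are independent uniform particles of $\A_k$ and the norm is taken over all the randomness. Fix $\lambda$ with $1<\lambda<\min(\rho,2^{1/d})$, and let
\[
R_k^*=\max_{j\le k}\lambda^{k-j}R_j .
\]
Note that $R_k^*\ge\lambda^k$. The next lemma holds whatever the gluing rule.

\begin{lemma}\label{lem:diam}
For every $q\ge1$ we have $\|\Delta_k\|_q\le C_qR_k^*$.
\end{lemma}

\begin{proof}
We may assume that $q$ is an integer with $\lambda^q>3$. Put $\Delta_k^+=\Delta_k+L$ and $Y_k=\max_{j\le k}\lambda^{k-j}\E[\Delta_j^+]$. The variable $\Delta^+_{k+1}$ is at most the sum of two independent copies of $\Delta_k^+$. For i.i.d.\ nonnegative $X,X'$, the inequalities of H\"older and Young give
\[
\E[(X+X')^q]\le2\E[X^q]+C\,\E[X^{q-1}]\E[X]\le3\E[X^q]+C'\,\E[X]^q .
\]
By iteration $\E[(\Delta_k^+)^q]\le C\sum_{j\le k}3^{k-j}\E[\Delta_j^+]^q$, so that $\|\Delta_k^+\|_q\le C_1Y_k$ for some $C_1$.

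Now let $j\ge M$. The distance between two cells of level $j-M$ in $\A_j$ is at most $4^M$ times the average of $\delta$ over all pairs of particles. The largest diameter of these $2^M$ cells has mean at most $2^{M/q}\|\Delta_{j-M}\|_q$. Since $Y_{j-M}\le\lambda^{-M}Y_j$, we obtain
\[
\E[\Delta_j^+]\le L+4^MR_j+2C_1\big(2^{1/q}/\lambda\big)^MY_j .
\]
Fix $M$ so that the coefficient of $Y_j$ is at most $1/2$. For $j<M$ we have $\Delta^+_j\le 2^ML$. Multiplying by $\lambda^{k-j}$ and maximizing over $j\le k$ gives $Y_k\le CR_k^*+Y_k/2$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:growth}
Assume $\kappa>0$. Then $R_{k+1}/R_k\to\rho$, and for every $q\ge1$,
\begin{equation}\label{eq:moments}
\|\Delta_m\|_q\le C_q\lambda^{m-k}R_k\qquad\text{for all }m\le k .
\end{equation}
If moreover $\kappa_k-\kappa\le Ce^{-ck^{1/3}}$, then $\rho^{-k}R_k$ has a limit in $(0,\infty)$.
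\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:unif} with $m=\lfloor k/2\rfloor$. Let $\xi$ be the distance between two uniform particles of $\A_{k+1}$. Let $\tilde\xi$ be the distance between the same particles when $A$ and $B$ are instead glued by identifying $\tilde a$ with $\tilde b$. With probability $1/2$ the two particles are in the same half. Otherwise $\tilde\xi$ is a sum of two independent distances, or in the Euclidean case the norm of a sum of two independent centered displacements. In both cases
\[
\|\tilde\xi\|_r=\rho\,(R_k-1).
\]
Moreover $|\xi-\tilde\xi|\le L+\delta(a,\tilde a)+\delta(b,\tilde b)$. The cell of level $m$ containing $\tilde a$ is distributed as $\A_m$. By H\"older's inequality and Lemma \ref{lem:diam},
\[
\|\delta(a,\tilde a)\|_2\le\|\Delta_m\|_2+\eta_m^{1/4}\|\Delta_k\|_4\le C\big(\lambda^{m-k}+\eta_m^{1/4}\big)R_k^* ,
\]
and likewise for $b$. Therefore
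\[
|R_{k+1}-\rho R_k|\le\eps_kR_k^*,\qquad\text{where }\eps_k=C\big(\lambda^{-k/2}+\eta_{\lfloor k/2\rfloor}^{1/4}\big)\to0 .
\]
The particles occupy $2^k$ distinct sites, so $R_k\ge c\,2^{k/d}$. Thus $\lambda^{-k}R_k$ is unbounded, and $R_k^*=R_k$ for infinitely many $k$. If this holds for a $k$ with $\eps_k\le\rho-\lambda$, then $R_{k+1}\ge\lambda R_k^*$, so it holds for $k+1$ too. Hence for all large $k$,
\[
R_k^*=R_k\qquad\text{and}\qquad|R_{k+1}/R_k-\rho|\le\eps_k .
\]
Lemma \ref{lem:diam} now gives \eqref{eq:moments}. Under the additional assumption $(\eps_k)$ is summable, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}, except the positivity of $\kappa$]
The convergence in $L^1$ is given by Proposition \ref{prop:unif} if $\kappa>0$, and is clear if $\kappa=0$. When $\kappa>0$, Proposition \ref{prop:growth} for the Euclidean distance yields
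\[
\kappa\,4^k\le\E[\capa(A-B)]\le C\,\E\big[(1+\Delta_k)^{d-2}\big]\le(3/2)^{(d-2)k/2+o(k)} .
\]
Since $(3/2)^3<4$, this forces $d\ge9$.
\end{proof}

\section{Transparency in high dimension}\label{sec:transp}

In this section $d\ge9$ and $\beta:=\max p\le1/8$, and \emph{all constants are absolute}. The following result completes the proof of Theorem \ref{thm:critical}.

\begin{proposition}\label{prop:transp}
There is $\beta_0>0$ such that, if $\beta\le\beta_0$, then $\kappa\ge3/4$ and $\kappa_k-\kappa\le Ce^{-ck^{1/3}}$.
\end{proposition}

Let $\nu_k$ be the law of $x-y$, where $x,y$ are independent uniform particles of $\A_k$. We measure how spread out a probability $\nu$ on $\Z^d$ is by its \emph{excess} over a threshold $s>0$:
\[
\ex(\nu,s)=\sum_x(\nu(x)-s)^+=\max_{S\subset\Z^d\text{ finite}}\big(\nu(S)-s\,\#S\big).
\]
This is the least mass that must be removed from $\nu$ to leave a measure bounded by $s$. It is a $1$-Lipschitz function of $\nu$ for the total variation distance.

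\subsection{Comparison with a uniform contact}

\begin{lemma}\label{lem:compare}
Assume $\kappa_k\ge3/4$. Let $\Phi$ be a function of two clusters of level $k$ and of a contact, with values in $[0,1]$. Then
\[
|\Eh\Phi-\Eu\Phi|\le1-\kappa_k\qquad\text{and}\qquad\Eh\Phi\le C\,(\Eu\Phi)^{3/4}.
\]
\end{lemma}

\begin{proof}
Since $\ow\le1$, we have $\Eh\Phi\ge\Eu[w\Phi]\ge\Eu\Phi-(1-\kappa_k)$. Applying this also to $1-\Phi$ gives the first bound. Since $w\le1$, we have $\Eh\Phi\le\Eu[\Phi/\ow]$. By H\"older's inequality, the second bound follows from $\E[\ow^{-4}]\le C$, which we now prove.

Let $m\le k$. Match the $2^m$ cells of level $k-m$ of $A$ with those of $B$ according to their labels. This gives $2^m$ independent pairs $(I,I')$. By monotonicity of the capacity, $\ow(A,B)\ge4^{-m}\ow(I,I')$ for each of them. By Markov's inequality, $\PP(\ow(I,I')<1/2)\le2(1-\kappa_{k-m})\le1/2$. Hence
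\[
\PP\big(\ow<4^{-m}/2\big)\le2^{-2^m}.
\]
This also holds for $m>k$, because $\ow\ge4^{-k}\kappa_0\ge4^{-k}/2$. The moment bound follows.
\end{proof}

We can now bound the screening caused by one level of the construction.

\begin{lemma}\label{lem:screen}
Assume $\kappa_k\ge3/4$. Then for every $s>0$,
\[
\kappa_k-\kappa_{k+1}\le C\min\big(4^k\beta,\ \ex(\nu_k,s)+4^ks^{7/9}\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $A,B$ be independent copies of $\A_{k+1}$ and let $(a,b,e)$ be a uniform contact, so that $\kappa_k-\kappa_{k+1}=\Eu[w_k-w]$. Let $A'$ be the half of $A$ not containing $a$, and $B'$ the half of $B$ not containing $b$. Call a pair $(a',b')\in A\times B$ \emph{new} if $a'\in A'$ or $b'\in B'$. We claim that
\[
\sum_ep(e)\,(w_k-w)(a,b,e)\le1\wedge\sum_{(a',b')\text{ new}}G(a-b-a'+b').
\]
If $a'-b'=a-b$ for some new pair, the right side equals $1$. Otherwise $w_k$ and $w$ have the same denominator. Then $w_k-w$ is at most the probability that the walk from $a-b-e$ visits $a'-b'$ for some new pair, and the claim follows from a union bound and $p*G\le G$. By symmetry between $A$ and $B$,
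\[
\kappa_k-\kappa_{k+1}\le2\,\E[\Phi],\qquad\Phi=1\wedge\sum_{a'\in A',\,b'\in B}G\big((a-a')-(b-b')\big).
\]

We apply Lemma \ref{lem:compare} to the last gluing in the construction of $A$, after averaging over $B$, $b$ and the address of $a$. It remains to bound the mean of $\Phi$ when that gluing is made by a uniform contact. Let $z$ and $z'\in A'$ be the two particles of this contact and $e'$ its step. By \eqref{eq:disp}, the difference $a-a'$ becomes $(a-z)\pm e'+(z'-a')$. Here $a-z$ has law $\nu_k$, the step $e'$ has law $p$, and the three objects $a-z$, $e'$ and $(A'-z',B-b)$ are independent.

The sum in $\Phi$ has $2\cdot4^k$ terms. Integrating over $e'$ bounds the mean of $\Phi$ by $2\cdot4^k\|G*p\|_\infty$. Integrating instead over $a-z$, with $\nu_k=(\nu_k-s)^++\nu_k\wedge s$, bounds it by $\ex(\nu_k,s)+2\cdot4^k\|G*(\nu_k\wedge s)\|_\infty$. We conclude with Lemma \ref{lem:conv} (ii).
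\end{proof}

\subsection{Spreading of the two-point function}

For a probability $\nu$ on $\Z^d$, let
\[
\Gamma\nu=\tfrac12\nu+\tfrac12\,\nu*p*\nu .
\]
By \eqref{eq:disp}, we would have $\nu_{j+1}=\Gamma\nu_j$ if the contact were uniform. Let $(Z_M)_{M\ge0}$ be a Galton--Watson process with $Z_0=1$ and offspring law uniform on $\{1,2\}$. By induction on $M$,
\begin{equation}\label{eq:GW}
\Gamma^M\nu=\E\big[\nu^{*Z_M}*p^{*(Z_M-1)}\big].
\end{equation}
Recall that $(2/3)^MZ_M$ converges almost surely to a positive variable $W$ of mean $1$, see \cite[Chapter I]{AN}.

\begin{lemma}\label{lem:spread}
There are constants $\eps\in(0,1/4]$ and $C$ such that, if $\kappa_k\ge1-\eps$, then
\[
\ex\big(\nu_k,\,6^{-k}e^{Ck^{2/3}}\big)\le C\,(3/4)^{k^{1/3}} .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:compare} applies at all levels $j\le k$, since $\kappa_j\ge\kappa_k$.

\medskip
\noindent\textsc{Reducing the excess.} We claim that there is $\gamma_0\in(0,1/4]$ such that, for $j<k$ and $0<\gamma\le\gamma_0$,
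\begin{equation}\label{eq:amplify}
\ex(\nu_j,s)\le\gamma\quad\Longrightarrow\quad\ex(\nu_{j+1},s/\gamma^2)\le\tfrac34\gamma .
\end{equation}
Let $S=\{x:\nu_{j+1}(x)>s/\gamma^2\}$. Then $s\,\#S\le\gamma^2$, so $\nu_j(S)\le\gamma+\gamma^2$. Write $\nu_j=\nu'+\nu''$, where $\nu'\le s$ and $\nu''$ has mass at most $\gamma$. The measure $\nu_j*\nu_j-\nu''*\nu''=\nu'*(\nu_j+\nu'')$ is bounded by $2s$. Therefore
\[
(\nu_j*p*\nu_j)(S)\le\gamma^2+2s\,\#S\le3\gamma^2 .
\]
Apply the second bound of Lemma \ref{lem:compare} to the proportion of pairs, taken in different halves, whose displacement is in $S$. We get
\[
\ex(\nu_{j+1},s/\gamma^2)\le\nu_{j+1}(S)\le\tfrac12(\gamma+\gamma^2)+C\gamma^{3/2},
\]
which proves \eqref{eq:amplify} for small $\gamma_0$.

\medskip
\noindent\textsc{Lowering the threshold.} Suppose that $\ex(\nu_j,s)\le\gamma_0$ for some $s\le1/8$. Normalize $\nu_j\wedge s$ into a probability $\tilde\nu$. It has the symmetries of $p$ and is bounded by $2s$, and $\nu_j$ is a mixture in which $\tilde\nu$ has weight at least $3/4$. By Lemma \ref{lem:conv} (i), we have $\|\tilde\nu^{*\ell}\|_\infty\le6^{-M}s$ for $\ell=\lceil C\,6^{2M/9}\rceil$. So \eqref{eq:GW} gives
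\[
\ex(\Gamma^M\nu_j,6^{-M}s)\le\PP\big(\mathrm{Binomial}(Z_M,3/4)<\ell\big).
\]
As $6^{2/9}<3/2$, the right side tends to $0$ when $M\to\infty$. Fix $M$ such that this probability and $2^{-M}$ are both at most $\gamma_0/2$, and set $\eps=2^{-M-1}\gamma_0$.

By the first bound of Lemma \ref{lem:compare}, $\nu_{i+1}$ is within total variation distance $\eps$ of $\Gamma\nu_i$ for all $i<k$. The map $\Gamma$ is $\frac32$-Lipschitz for this distance. So if $j+M\le k$, the distance between $\nu_{j+M}$ and $\Gamma^M\nu_j$ is at most $2^M\eps=\gamma_0/2$, and therefore
\[
\ex(\nu_{j+M},6^{-M}s)\le\gamma_0 .
\]
To start the induction, note that $\nu_0$ is the Dirac mass at $0$. By \eqref{eq:GW}, $\ex(\Gamma^M\nu_0,1/8)\le\PP(Z_M=1)=2^{-M}$, so $\ex(\nu_M,1/8)\le\gamma_0$ if $M\le k$. We have proved that
\begin{equation}\label{eq:typical}
\ex\big(\nu_j,6^{M-j}/8\big)\le\gamma_0\qquad\text{for every multiple $j$ of $M$ in }[M,k].
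\end{equation}

\medskip
\noindent\textsc{Conclusion.} We may assume that $k$ exceeds an absolute constant. Choose $j$ as in \eqref{eq:typical} so that $h=k-j$ lies in $[k^{1/3},k^{1/3}+M]$. Apply \eqref{eq:amplify} $h$ times, with $\gamma=\gamma_0(3/4)^i$ for $0\le i<h$. The excess becomes at most $(3/4)^h$, and the threshold is multiplied by at most $e^{Ch^2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transp}}

Let $\eps$ be as in Lemma \ref{lem:spread}. We have $\kappa_0=1/G(0)$, and $G(0)-1=(G*p)(0)\le C\beta$ by Lemma \ref{lem:conv} (ii). Since $6^{7/9}>4$, Lemmas \ref{lem:screen} and \ref{lem:spread} show that
\[
\kappa_j\ge1-\eps\quad\Longrightarrow\quad\kappa_j-\kappa_{j+1}\le C\min\big((4^j\beta)^{3/4},\,e^{-cj^{1/3}}\big).
\]
By dominated convergence, we can choose $\beta_0\le1/8$ so that for all $\beta\le\beta_0$,
\[
1-\kappa_0+C\sum_{j\ge0}\min\big((4^j\beta)^{3/4},\,e^{-cj^{1/3}}\big)\le\eps .
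\]
An induction then gives $\kappa_j\ge1-\eps$ for all $j$. Summing the bound on $\kappa_j-\kappa_{j+1}$ over $j\ge k$ gives the announced rate, with a smaller $c$.\qed

\section{The limiting tree}\label{sec:limit}

\subsection{The ghost tree}\label{sec:ghost}

Let $\K=\{0,1\}^{\mathbb N}$, with the product topology and the uniform measure. For each nonempty finite word $v$, let $\zeta_v$ be uniform in the set $v\K$ of sequences starting with $v$, independently over $v$. Define a tree $\mathcal G_M$ on $\{0,1\}^M$ as follows: for each word $v$ of length less than $M$, an edge joins the prefixes of length $M$ of $\zeta_{v0}$ and $\zeta_{v1}$. Thus $\mathcal G_{M+1}$ is distributed as two independent copies of $\mathcal G_M$ joined at uniform vertices.

For $u,u'\in\K$, let $Z_M(u,u')$ be the number of vertices on the path of $\mathcal G_M$ between the prefixes of $u$ and $u'$. This path enters each of its vertices $v$ at a point $vs_v\in\K$ and leaves it at a point $vt_v\in\K$. The first entry point is $u$, the last exit point is $u'$, and the others are the variables $\zeta$ that define the edges of the path.

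If $u,u'$ are independent and uniform, then so are all the $s_v,t_v$, given the path. At the next depth, $v$ is replaced by one vertex if $s_v$ and $t_v$ have the same first digit, and by two otherwise. So $(Z_M(u,u'))_{M\ge0}$ is the Galton--Watson process of \eqref{eq:GW}, and
\[
W(u,u')=\lim_{M\to\infty}(2/3)^MZ_M(u,u')
\]
exists almost surely and has the law of $W$.

\subsection{Convergence}

A point of $\K$ determines a particle of $\A_k$ through its first $k$ digits. Let $\delta_k(u,u')$ be the graph distance between the particles determined by $u$ and $u'$, and let $\mathsf x_k(u,u')$ be the difference of their positions. We divide each of these by the corresponding $R_k$, and view $f_k=(\delta_k,\mathsf x_k)$ as a random element of $C(\K^2,\mathbb R\times\mathbb R^d)$.

\begin{proposition}\label{prop:cv}
Assume $\kappa>0$. Then $f_k$ converges in distribution, for the uniform norm, to a limit $f=(\delta_\infty,\mathsf x)$ whose law is characterized as follows. Let $u_1,u_2,\ldots$ be independent uniform points of $\K$, independent of the rest.
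\begin{itemize}
\item Jointly with $(u_i)$, the array $(\delta_\infty(u_i,u_j))$ has the law of $(W(u_i,u_j))$.
\item Given these variables, $(\mathsf x(u_i,u_j))$ is a centered Gaussian array with independent coordinates, and each coordinate of $\mathsf x(u_i,u_j)$ has variance $\delta_\infty(u_i,u_j)/d$.
\end{itemize}
\end{proposition}

Since $\mathsf x(u,u'')=\mathsf x(u,u')+\mathsf x(u',u'')$, the variances determine all covariances. The sequence $(u_i)$ is dense and $f$ is continuous, so the two properties do determine the law of $f$.

\begin{proof}
Fix $q$ with $2^{1/q}<\lambda$. By \eqref{eq:moments}, for either distance,
\begin{equation}\label{eq:osc}
\big\|\text{largest diameter of a cell of level }m\text{ in }\A_k\big\|_q\le C\big(2^{1/q}/\lambda\big)^{k-m}R_k .
\end{equation}
This controls the supremum of $|f_k|$ and its oscillation on each product $v\K\times v'\K$. By the Arzel\`a--Ascoli theorem, $(f_k)$ is tight. Let $f$ be its limit along a subsequence. By diagonal extraction, we may assume that for every $M$ the sequence $f_{k-M}$ has a limit $f^{(M)}$ along the same subsequence.

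\medskip
\noindent\textsc{Decomposition at depth $M$.} Fix $M$, let $k$ be large and set $m=\lfloor k/2\rfloor$. Build $\A_k$ from its $2^M$ cells of level $k-M$, using the coupling of Proposition \ref{prop:unif} at each of the $2^M-1$ remaining gluings. At each gluing, the addresses of $\tilde a$ and $\tilde b$ are uniform given everything that came before. Completed with independent digits, they provide variables $\zeta_v$, $1\le|v|\le M$, which are distributed as in Section \ref{sec:ghost} and independent of the cells of level $k-M$.

With probability at least $1-2^M\eta_m$, every contact particle lies in the same cell of level $m$ as the corresponding $\zeta_v$. The cells of level $k-M$ are then joined like the vertices of $\mathcal G_M$. By \eqref{eq:osc}, moving the contacts to the $\zeta_v$ and neglecting the $2^M-1$ bonds changes $f_k$ by a quantity that tends to $0$ uniformly, in probability. Moreover $R_{k-M}/R_k\to\rho^{-M}$. It follows that $f$ has the law of
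\begin{equation}\label{eq:decomp}
(u,u')\longmapsto\sum_v\Big((2/3)^M\delta^v(s_v,t_v),\ (2/3)^{M/2}\,\mathsf x^v(s_v,t_v)\Big).
\end{equation}
Here $v$ runs along the path of $\mathcal G_M$ from $u$ to $u'$, and the $(\delta^v,\mathsf x^v)$ are independent copies of $f^{(M)}$, independent of the $\zeta$'s.

By \eqref{eq:moments}, each moment of $\sup|f^{(M)}|$ is bounded uniformly in $M$. Let $(\xi,\chi)$ be the value of $f^{(M)}$ at two independent uniform points. Our normalization and the symmetries of the lattice give $\E[\xi]=1$, $\E[\chi]=0$ and $\mathrm{Cov}(\chi)=\mathrm{Id}/d$.

\medskip
\noindent\textsc{Letting $M\to\infty$.} Evaluate \eqref{eq:decomp} at the pairs formed from $u_1,\ldots,u_N$. Condition on the first $M$ digits of these points and of the $\zeta_v$, and consider the subtree of $\mathcal G_M$ spanned by the prefixes of the $u_i$. At most $2N$ of its vertices are such prefixes or branch points. Their total contribution to \eqref{eq:decomp} tends to $0$ in probability.

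The other vertices form at most $2N$ segments, and a path between two of the $u_i$ either contains a segment or avoids it. Orient each segment. The entry and exit points of its vertices come from distinct variables $\zeta$, so these vertices contribute independent copies of $(\xi,\chi)$, up to the scaling factors. Let $\ell$ be the number of vertices of a segment, and note that $(2/3)^M\ell$ is tight. By Chebyshev's inequality, the segment contributes $(2/3)^M\ell+o(1)$ to the first component, in probability. By Lyapunov's central limit theorem, its contribution to the second is asymptotically Gaussian with covariance $(2/3)^M\ell\,\mathrm{Id}/d$, independently for different segments.

Since $(2/3)^MZ_M(u_i,u_j)\to W(u_i,u_j)$, and the conditioning determines the $u_i$ in the limit, $f$ has the two stated properties. All subsequential limits therefore have the same law.
\end{proof}

Let $\T$ be the quotient of $\K$ by the pseudo-distance $\delta_\infty$, with the image $\mu$ of the uniform measure. Uniform convergence of $\delta_k$ gives Gromov--Hausdorff--Prokhorov convergence of the rescaled trees $\A_k$ to $(\T,\mu)$. As a limit of finite trees with vanishing edge lengths, $\T$ is a compact real tree, see \cite{Eva}. Lemma \ref{lem:diam} also applies to $\mathcal G_M$, so the same tightness argument shows that $\T$ is the limit of $(2/3)^M\mathcal G_M$.

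Set $\phi(u)=\int\mathsf x(u,u')\,\mathrm du'$ and $\mathcal K=\phi(\K)$. Given $\delta_\infty$, the continuous function $\phi$ has the increments of a Brownian motion indexed by $\T$. Uniform convergence of $\mathsf x_k$ gives Hausdorff convergence of the centered and rescaled sets $\A_k$ to $\mathcal K$.

Under the assumptions of Theorem \ref{thm:main}, Propositions \ref{prop:growth} and \ref{prop:transp} show that $R_k\sim c\rho^k$ for both distances. As $(3/2)^k=n^{1/D}$, this proves the two convergences in the theorem.

\subsection{Hausdorff dimensions}

\noindent\textsc{Upper bound.} Let $v$ be a word of length $M$. By \eqref{eq:moments} and $R_{k-M}/R_k\to\rho^{-M}$, we have for every $s>0$
\[
\E\big[\diam_{\delta_\infty}(v\K)^s\big]\le C_s(2/3)^{Ms},\qquad\E\big[\diam(\phi(v\K))^{2s}\big]\le C_s(2/3)^{Ms}.
\]
For $s=D$, the sums over the $2^M$ words $v$ are bounded in $M$. The diameters tend to $0$ uniformly by continuity. By Fatou's lemma, $\T$ and $\mathcal K$ almost surely have finite Hausdorff measure in dimensions $D$ and $2D$ respectively.

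\medskip
\noindent\textsc{Lower bound.} The function $\varphi(t)=\E[e^{-tW}]$ satisfies
\[
\varphi(3t/2)=\tfrac12\varphi(t)\big(1+\varphi(t)\big).
\]
Since $W>0$, it tends to $0$ at infinity. Hence $\varphi(3t/2)/\varphi(t)\to1/2$, and $\varphi(t)=t^{-D+o(1)}$. For $0<s<D$ the integral $\int_0^\infty t^{s-1}\varphi(t)\,\mathrm dt$ converges, that is, $\E[W^{-s}]<\infty$. Let $\mathcal N$ be a Gaussian vector with covariance $\mathrm{Id}/d$. By Proposition \ref{prop:cv}, and since $2s<d$,
\[
\E\iint\frac{\mathrm du\,\mathrm du'}{\delta_\infty(u,u')^s}=\E[W^{-s}]<\infty,\qquad
\E\iint\frac{\mathrm du\,\mathrm du'}{|\phi(u)-\phi(u')|^{2s}}=\E[W^{-s}]\,\E\big[|\mathcal N|^{-2s}\big]<\infty .
\]
Frostman's energy criterion \cite[Theorem 4.13]{Fal}, which holds in any compact metric space, gives $\dim_{\mathrm H}(\T)\ge s$ and $\dim_{\mathrm H}(\mathcal K)\ge2s$ almost surely. Letting $s\uparrow D$ completes the proof of Theorem \ref{thm:main}.\qed

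\medskip
The smallness of $\max p$ was used only in Section \ref{sec:transp}, and our value of $\beta_0$ is not explicit. In view of Proposition \ref{prop:cv}, the natural remaining question is the following.

\begin{open}
Is $\kappa>0$ for the simple random walk in every dimension $d\ge9$?
\end{open}

\section{Appendix}

The next lemma is a lattice analogue of the bound of Bobkov and Chistyakov \cite{BC} on the density of a sum. Its proof adapts the Fourier method of Esseen \cite{Ess}. We need constants that do not depend on $d$, and no moment assumption.

\begin{lemma}\label{lem:conv}
There is an absolute constant $C$ such that the following holds for every $d\ge9$.
\begin{enumerate}
\item[$\mathrm{(i)}$] Let $\nu$ be a probability on $\Z^d$, invariant under permutations and sign changes of the coordinates, with $\|\nu\|_\infty\le1/4$. Then $\|\nu^{*\ell}\|_\infty\le C\|\nu\|_\infty\,\ell^{-9/2}$ for all $\ell\ge1$.
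\item[$\mathrm{(ii)}$] If $\beta=\max p\le1/4$, then $\|G*p\|_\infty\le C\beta$. Moreover $\|G*g\|_\infty\le C\|g\|_\infty^{7/9}$ for every $g\ge0$ of total mass at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Assertion} (i). Let $X,X_1,X_2,\ldots$ be i.i.d.\ with law $\nu$, let $S_\ell=X_1+\cdots+X_\ell$, and let $r$ be a median of the Euclidean norm $|X|$. Since $\nu(0)\le1/4$, we have $r>0$. We first show that
\begin{equation}\label{eq:esseen}
\sup_x\PP(|S_\ell-x|\le r)\le C\ell^{-9/2}.
\end{equation}
Let $\theta$ be a centered Gaussian vector with covariance $r^{-2}\mathrm{Id}$, and let $\hat\nu$ be the characteristic function of $\nu$. Then
\[
e^{-1/2}\,\PP(|S_\ell-x|\le r)\le\E\big[e^{-|S_\ell-x|^2/2r^2}\big]\le\E\big[|\hat\nu(\theta)|^\ell\big].
\]

Let $\mathcal E$ be the event that each of $X_1,\ldots,X_9$ is at distance at least $r/5$ from the linear span of the previous ones. By symmetry, the law of $X$ given $|X|$ has covariance $|X|^2\mathrm{Id}/d$. So for a subspace $H$ of dimension at most $8$, the ratio $\mathrm{dist}(X,H)^2/|X|^2$ lies in $[0,1]$ and has conditional mean at least $1/9$. It exceeds $1/25$ with conditional probability at least $1/15$. As $\PP(|X|\ge r)\ge1/2$, we get $\PP(\mathcal E)\ge30^{-9}$.

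For fixed $\theta$, the inequality $|\cos t|\le1-\frac12\sin^2t$ and Jensen's inequality give
\[
|\hat\nu(\theta)|^\ell\le\exp\Big(-\frac\ell2\,\E[\sin^2(\theta\cdot X)]\Big)\le\E\Big[\exp\Big(-c\ell\sum_{i=1}^9\sin^2(\theta\cdot X_i)\Big)\,\Big|\,\mathcal E\Big],
\]
where $c=30^{-9}/18$. Now fix $X_1,\ldots,X_9$ satisfying $\mathcal E$ and integrate over $\theta$. Given $\theta\cdot X_1,\ldots,\theta\cdot X_{i-1}$, the variable $\theta\cdot X_i$ is Gaussian with variance at least $1/25$, so its law modulo $\pi$ has a bounded density. Each of the nine factors therefore contributes at most $C\ell^{-1/2}$, which proves \eqref{eq:esseen}.

Let now $\ell\ge2$ and $h=\lfloor\ell/2\rfloor$, and let $\iota$ be the first index with $|X_\iota|\le r$. For $i\le h$, we condition on $X_1,\ldots,X_{i-1}$ and sum over the value of $X_i$:
\[
\PP(S_\ell=x,\ \iota=i)\le2^{1-i}\,\|\nu\|_\infty\sup_y\PP(|S_{\ell-i}-y|\le r)\le C\,2^{-i}\|\nu\|_\infty\ell^{-9/2}.
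\]
Integrating over $X_\ell$ gives $\PP(S_\ell=x,\ \iota>h)\le2^{-h}\|\nu\|_\infty$. Summing these bounds proves (i).

\medskip
\noindent\textit{Assertion} (ii). By (i), $\|p^{*t}\|_\infty\le C\beta t^{-9/2}$ for $t\ge1$. Summing over $t$ gives the first bound. For the second, let $s=\|g\|_\infty\le1$ and note that
\[
\|G*g\|_\infty\le\sum_{t\ge0}\min\big(s,\,C(1+t)^{-9/2}\big)\le C's^{7/9}.\qedhere
\]
\end{proof}

\end{document}
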